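# A two-point function criterion for the Erdős–Rényi universality class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider percolation on finite graphs with inhomogeneous edge probabilities and no symmetry. Suppose that the matrix of connection probabilities has comparable row sums of order $n^{1/3}$, a bounded triangle diagram, and a second eigenvalue $o(n^{1/3})$. We prove that the cluster sizes then converge to the standard multiplicative coalescent, and that the clusters converge in the Gromov–Hausdorff–Prokhorov sense to the Erdős–Rényi continuum graph. The triangle diagram need not be small and the degrees may stay bounded. Given the first two conditions, the third is necessary and sufficient for the critical clusters to be equidistributed.

## 1 Introduction

Aldous [3] found the limit of the component sizes in a critical $G(n,p)$, and Addario-Berry, Broutin and Goldschmidt [1] found the limit of their geometry. These limits are expected to describe every high-dimensional, well-connected percolation model without dominant vertices. The evidence has been collected along two lines.

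- **Inhomogeneous random graphs.** Metric limits are known for rank-1 graphs [8, 14], for finitely many types [7] and for graphons [6]. Haig and Wang [16] treat bipartite graphs with i.i.d. weights and their intersection graphs. These proofs use an exact product structure or a branching process approximation.
- **Percolation on high-dimensional graphs.** Borgs, Chayes, van der Hofstad, Slade and Spencer [12, 13] showed that a small triangle diagram on a transitive graph gives the Erdős–Rényi orders of magnitude. Blanc-Renaudie, Broutin and Nachmias [9] obtained the metric limit for the hypercube and related graphs of diverging degree. Blanc-Renaudie and Nachmias [11] obtained the limit of the sizes on the high-dimensional torus, and announced a separate paper on the metric. For clusters in $\mathbb Z^d$, see [10].

Both lines rest on one fact: two large clusters merge at a rate proportional to the product of their sizes. When short cycles are present, this rate depends on how the clusters avoid each other locally, and proving the fact is the main difficulty in [11]. We derive it, and the metric limit, from assumptions on the two-point function alone.

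### 1.1 Percolation on a weighted graph

Let $V$ be a set of $n$ vertices, where $n\to\infty$ along some sequence. Let $J=(J_{xy})$ be a symmetric nonnegative matrix with zero diagonal. Edges arrive on the pairs $\{x,y\}$ according to independent Poisson processes of rates $J_{xy}$. Let $G_s$ be the graph at time $s$, ignoring multiplicities. Bond percolation with probabilities $p_{xy}$ is $G_1$ with $J_{xy}=-\log(1-p_{xy})$.

Write $\mathcal P_s$ for the set of clusters of $G_s$, and $K_x(s)$ for the cluster of $x$. Set
$$T_s(x,y)=\mathbb P(y\in K_x(s)),\qquad \chi_x(s)=\mathbb E|K_x(s)|,\qquad \chi(s)=\max_x\chi_x(s).$$
The matrix $T_s=\mathbb E\sum_{A\in\mathcal P_s}1_A1_A^{\top}$ is positive semidefinite. Let $\lambda_2(s)$ be its second largest eigenvalue, counted with multiplicity.

### 1.2 Assumptions on the two-point function

Fix $\Lambda\ge1$. The first assumption places time $1$ in the critical window and excludes hubs: for all $x$ and all $s\le1$,
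$$\sum_yJ_{xy}\le\Lambda,\qquad \Lambda^{-1}\le n^{-1/3}\chi(1)\le\Lambda,\qquad \chi_x(s)\ge\Lambda^{-1}\chi(s).\tag{H-size}$$
Its last part is automatic on transitive graphs. The second assumption is the triangle condition of Aizenman and Newman [2]:
$$\max_xT_1^3(x,x)\le\Lambda.\tag{H-triangle}$$
The third is that, for some $\epsilon_n\to0$ and all $s\le1$,
$$\lambda_2(s)\le\Lambda\chi(s)^4/n+\epsilon_nn^{1/3}.\tag{H-gap}$$
The first term on the right makes this easier to check in examples. Theorem 1.2 shows that it can be removed.

### 1.3 Main results

Put $s_t=1+tn^{-1/3}$. Let $\mathcal M(\lambda)=(\mathcal M_i(\lambda))_{i\ge1}$ be the limit in [1] of the components of $G(n,n^{-1}+\lambda n^{-4/3})$. Let $\mathbf Z(\lambda)$ be the sequence of their masses, which are a.s. positive and distinct. Given a sequence $t_n$, let $\mathcal C_1,\mathcal C_2,\dots$ be the clusters of $G_{s_{t_n}}$ in decreasing order of size, with graph distance $d$ and counting measure $\mu$.

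**Theorem 1.1 (Universality).** *Assume (H-size), (H-triangle) and (H-gap). There are deterministic sequences $a_n,\beta_n,\varrho_n$ in a compact subset of $(0,\infty)$, and a bounded sequence $\theta_n$, such that the following hold whenever $\theta_n+\beta_nt_n\to\lambda\in\mathbb R$.*

1. *$(a_nn^{-2/3}|\mathcal C_i|)_{i\ge1}\Rightarrow\mathbf Z(\lambda)$ in $\ell^2$. This holds jointly for finitely many $\lambda$, the limit being the standard multiplicative coalescent.*
2. *In the product Gromov–Hausdorff–Prokhorov (GHP) topology,*
$$\big(\mathcal C_i,\ \varrho_n^{-1}n^{-1/3}d,\ a_nn^{-2/3}\mu\big)_{i\ge1}\Longrightarrow\mathcal M(\lambda).$$

Some assumption like (H-gap) is needed: two disjoint complete graphs satisfy the other two assumptions and produce two independent coalescents. The next result identifies what (H-gap) means. For $w:V\to[0,1]$, write $w(A)=\sum_{x\in A}w(x)$ and $\bar w=\sum_xw(x)\chi_x(1)/\sum_x\chi_x(1)$.

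**Theorem 1.2 (Equidistribution).** *Assume (H-size) and (H-triangle). The following are equivalent.*

- *(a) (H-gap) holds.*
- *(b) $\sup_{s\le1}\lambda_2(s)=o(n^{1/3})$.*
- *(c) For all bounded $t_n$, all $w_n:V\to[0,1]$ and all $i$, we have $w_n(\mathcal C_i)-\bar w_n|\mathcal C_i|=o_{\mathbb P}(n^{2/3})$.*

*When they hold, the Prokhorov distance on $(\mathcal C_i,n^{-1/3}d)$ between $n^{-2/3}w_n$ and $n^{-2/3}\bar w_n\mu$ tends to $0$ in probability.*

Thus, under (H-size) and (H-triangle), equidistribution alone forces the full Erdős–Rényi limit. We give one application from each line of work above.

**Corollary 1.3.** *The conclusions of both theorems hold for bond percolation around the critical point of [12] on the following graphs, as $n=r^d\to\infty$:*

- *nearest-neighbour tori $\mathbb Z_r^d$, with $d$ above an absolute constant;*
- *Hamming graphs $K_r^d$;*
- *sufficiently spread-out tori of fixed range and fixed dimension $d>6$.*

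**Corollary 1.4.** *Suppose that $J$ has largest eigenvalue $1$, with a positive eigenvector $v$ such that $\max v/\min v$ is bounded. Suppose that its second eigenvalue stays bounded away from $1$, and that $\max J_{xy}=o(n^{-1/3})$. Then the conclusions of both theorems hold.*

The critical bipartite model of [16], with weights in a compact subset of $(0,\infty)$, satisfies these conditions after a time change by a factor $1+O_{\mathbb P}(n^{-1/2})$. Theorem 1.2, applied to weights supported on one colour, then gives the limit of the intersection graph and the consistency of the two rankings. For such weights this recovers the results of [16], up to the values of the constants.

**Discussion.** We do not identify the constants, and (H-size) excludes the heavy-tailed regimes of [16]. Contracting barely subcritical clusters into blobs is a strategy taken from [7, 9, 11]. The new ingredient is Proposition 2.2, which replaces the spectral contraction of [11] by a reverse martingale. It is close in spirit to the indistinguishability theorem of Lyons and Schramm [21].

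**Organisation of the paper.** Section 2 states the intermediate results and Section 3 proves them and the theorems. The appendices contain a lower mass bound and the proofs of the corollaries.

## 2 Contacts between large clusters

We assume (H-size) and (H-triangle) throughout, and (H-gap) from Section 2.2 on. Constants $c,C$ depend only on $\Lambda$. Constants $c_M,C_M$ may also depend on a bound $M\ge1$ for the window parameter.

### 2.1 Standard tools and a priori estimates

A superscript $W$ refers to the graph induced on $V\setminus W$, called the graph *off $W$*. We set $K_x^W=\emptyset$ for $x\in W$. Write
$$J(A,B)=\sum_{u\in A,\,v\in B}J_{uv},\qquad \Sigma(s)=\sum_x\chi_x(s).$$

We use two standard facts. The first is the *Markov property*: given a cluster $A\in\mathcal P_s$ and its history up to $s$, the edges off $A$ and the edges arriving after $s$ keep their original law. The second is the BK inequality, applied to the variables that record whether a pair receives an edge in a given time interval. BK yields the tree-graph bounds of [2]. In particular, for $R$ with nonnegative entries,
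$$\mathbb E|K_x(s)|^j\le C_j\chi(s)^{2j-1},\qquad \mathbb E\sum_{A\in\mathcal P_s}|A|\langle1_A,R1_A\rangle\le\chi(s)\operatorname{Tr}(T_s^2R).\tag{2.1}$$
For $s<s'$, let $K_B(s')$ be the cluster of $G_{s'}$ containing $B\in\mathcal P_s$. Decomposing a path at its first new edge, or at its last exit from $B$, gives
$$T_{s'}\le T_s+(s'-s)T_sJT_{s'},\qquad \mathbb E\big[|K_B(s')|\,\big|\,B\in\mathcal P_s\big]\le|B|\big(1+\Lambda(s'-s)\chi(s')\big).\tag{2.2}$$
Matrix inequalities are entrywise. The moment bounds in (2.1) and (2.2) also hold off any $W$, with the same right-hand sides.

We also need a last-exit bound. Fix $s\le1$, a set $S\ni x$, and a $[0,1]$-valued function $\psi$ of vertex sets. Then
$$\mathbb E\sum_{w\in K_x(s)\setminus S}\psi(K^S_w(s))\le\sum_{u\in S}T_s(x,u)\,\xi_S(u),\qquad \xi_S(u):=\mathbb E\sum_{B\in\mathcal P^S_s}J(u,B)|B|\psi(B)\le\Lambda\chi(s).\tag{2.3}$$
Indeed, given $B\in\mathcal P_s^S$, a path from $x$ to $B$ first reaches some $u\in S$ off $B$, and then uses an edge from $u$ to $B$.

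**Proposition 2.1.** *Fix $M\ge1$.*

- *(a) For $s\le1$ and any $W$, $\ \mathbb E\sum_{A\in\mathcal P_s^W}|A|\sum_{u\in A}(T_11_A(u))^2\le Cn\chi(s)$.*
- *(b) $\chi(1-\delta)\asymp(\delta+n^{-1/3})^{-1}$ for $\delta\in[0,1]$, and $\chi(s_M)\le C_Mn^{1/3}$.*
- *(c) For $s\le s_M$ and $0<N\le n^{2/3}$, $\ \mathbb P(|K_x(s)|\ge N)\le C_MN^{-1/2}$. Hence $\mathbb E[|K_x(s)|\wedge N]\le C_M\sqrt N$.*
- *(d) Let $\phi_x\in[0,|K_x(s)|^j]$ be a function of the cluster of $x$, viewed as a rooted graph, which increases when edges are added. Then $\operatorname{Var}\sum_x\phi_x\le C_jn\chi(s)^{4j+1}$.*
- *(e) Assume (H-gap) and fix $L$. For $n\ge n_0(L)$, the Schatten norm satisfies $\|T_s\|_4\le C_M\chi(s)$ on $[s_{-L},s_M]$.*

By (e) and Hölder's inequality, the trace of a product of four such matrices $T_s$ and at most two factors $J$ is at most $C_M$ times the product of the four values $\chi(s)$. We call this the *square bound*.

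### 2.2 Averaging of vertex weights

Fix $A\subset V$ and $g:V\setminus A\to[0,\infty)$ with total mass at most $\Lambda n$. Define
$$f(B)=\frac{g(B)}{|B|},\qquad f_s(x)=f(K^A_x(s)),\qquad \mathbf Q[F]=n^{-4/3}\,\mathbb E\sum_{x\notin A}|K_x^A(1)|\,F(x).$$
The measure $\mathbf Q$ has mass at most $C$. The weight $|K^A_x(1)|$ is constant on each cluster at each time $s\le1$. Jensen's inequality therefore shows that $\mathbf Q[\Phi(f_s)]$ is non-increasing in $s\le1$ for every convex $\Phi$. Put $\Gamma=4\Lambda^2$.

**Proposition 2.2.** *For $\epsilon\in(0,1)$ and $M\ge1$ there are $L>M$ and $n_0$ with the following property. For all $n\ge n_0$, all $A$ with $|A|\le Mn^{2/3}$ and all $g$ as above, there is $\gamma\in[0,\Gamma]$ such that*
$$\mathbf Q[\,|f_s-\gamma|\,]\le CH\epsilon+\mathbf Q[(f_{s_{-L}}-H)_+]\qquad\text{for all } s\in[s_{-M},1],\ H\ge\Gamma.$$

We apply this with $g$ counting the contacts with another cluster. Let
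$$\kappa(A,B)=\frac{nJ(A,B)}{|A||B|}.$$

**Proposition 2.3.** *Fix $t\le0$ and $\eta>0$. The oscillation of $\kappa(A,B)$, over pairs of distinct clusters of $G_{s_t}$ with at least $\eta n^{2/3}$ vertices, tends to $0$ in probability.*

### 2.3 A coupling with the rank-1 graph

We use the following result ([3, Proposition 4] and [8, Theorem 7.3], as stated in [7, Section 3.1]).

**Theorem 2.4.** *Given finitely many masses $m_i>0$, join $i\ne j$ independently with probability $1-e^{-qm_im_j}$. Let $\sigma_r=\sum_im_i^r$. Suppose that along a sequence, for some $\eta_0,r_0>0$,*
$$\frac{\sigma_3}{\sigma_2^3}\to1,\qquad q-\frac1{\sigma_2}\to\lambda,\qquad \frac{\max m_i}{\sigma_2\wedge\sigma_2^{3/2+\eta_0}}\to0,\qquad \frac{\sigma_2^{r_0}}{\min m_i}\to0.$$
*Then the ranked component masses converge in law to $\mathbf Z(\lambda)$ in $\ell^2$. The components, with distances multiplied by $\sigma_2$, converge to $\mathcal M(\lambda)$ in the product GHP topology.*

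Let $k=k(n)\to\infty$ slowly, with $k\le\log n$, and let $\mathcal F=\sigma(G_{s_{-k}})$. The clusters of $G_{s_{-k}}$ are called *blobs*. Its edges are *early*, and all other edges are *late*. A blob $B$ has mass $m_B=n^{-2/3}|B|$. It is *big* if $m_B\ge k^{-6}$, and is *dust* otherwise.

Let $\sigma_r=\sum_{B\text{ big}}m_B^r$. Let $\kappa_n$ and $\bar\kappa_n$ be the minimum and maximum of $\kappa$ over pairs of distinct big blobs. We take $k$ so slowly growing that the square bound holds down to time $s_{-k}$ and that
$$k^{20}(\bar\kappa_n-\kappa_n)\xrightarrow{\ \mathbb P\ }0,\qquad k\sup_w\mathbf Q[\,|f_{s_{-k}}-\bar w|\,]\to0.\tag{2.4}$$
In the second limit, $A=\emptyset$ and $g=w$ takes values in $[0,1]$. Propositions 2.2 and 2.3 allow this choice, since $\mathbf Q[f_s]=\bar w\,\mathbf Q[1]$ and $\mathbf Q[1]\asymp1$ when $A=\emptyset$.

Let $\mathcal H_t$ be the graph on the big blobs formed by the late edges of $G_{s_t}$. Set
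$$a_n=\frac{(\mathbb E\sigma_3)^{1/3}}{\mathbb E\sigma_2},\qquad \beta_n=\frac1{a_n^2k\,\mathbb E\sigma_2},\qquad \theta_n^*=\frac{k\kappa_n-1/\sigma_2}{a_n^2}.$$

**Lemma 2.5.** *We have $a_n\asymp\beta_n\asymp k\,\mathbb E\sigma_2\asymp1$ and $\sigma_2/\mathbb E\sigma_2\to1$ in probability. The sequence $\theta_n^*$ is tight. Moreover:*

1. *Given $\mathcal F$, with probability $1-o_{\mathbb P}(1)$ the process $(\mathcal H_t)_{|t|\le M}$ coincides with a rank-1 graph process with masses $a_nm_B$. Its parameters satisfy the conditions of Theorem 2.4 in probability, with $q-1/(a_n^2\sigma_2)=\theta_n^*+\beta_nt+o_{\mathbb P}(1)$.*
2. *The expected number of pairs $(x,y)$ joined in $G_{s_M}$ by a self-avoiding path that meets dust is at most $C_Mn^{4/3}/k$.*

### 2.4 Distances

Let $\operatorname{ecc}(x)=\max_{y\in K_x}d(x,y)$. The next lemma is proved in Appendix A.

**Lemma 2.6.** *For $M\ge1$ and $r\in(0,1)$,*
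$$\lim_{\vartheta\to0}\limsup_n\sup_{s\le s_M}\mathbb P\Big(\exists x:\ \operatorname{ecc}(x)\ge rn^{1/3},\ |\mathrm{Ball}(x,rn^{1/3})|\le\vartheta n^{2/3}\ \text{ in }G_s\Big)=0.$$

Let $\ell(x,y)$ be the distance in $\mathcal H_t$ between the blobs of $x$ and $y$. It is infinite if they are not big blobs of one component.

**Proposition 2.7.** *There is an $\mathcal F$-measurable $\bar\zeta_n=O_{\mathbb P}(1/k)$ such that, for bounded $t=t_n$ and any $\epsilon>0$, all but $o_{\mathbb P}(n^{4/3})$ of the connected pairs $(x,y)$ of $G_{s_t}$ satisfy*
$$\ell(x,y)<\infty\qquad\text{and}\qquad |n^{-1/3}d(x,y)-\bar\zeta_n\ell(x,y)|\le\epsilon.$$

## 3 Proofs

### 3.1 Proof of Proposition 2.1

Parts (a) and the first half of (b) adapt Hutchcroft's argument [18] to graphs without symmetry. The entropy bound in (c) is the method of [15, 18].

**(a)** Write $T=T_1$ and
$$I_{ijl}=\sum_{u,b}T^i(u,b)\,T^j(u,b)\,T^l(u,b).$$
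The left side of (a) is at most $\sum\mathbb P(o,u,x,y\text{ are connected in }G_s)\,T(u,x)T(u,y)$. Apply the four-point tree-graph bound and sum over $o$ first. This gives at most $\chi(s)(I_{222}+2I_{312})$.

In an orthonormal eigenbasis $(\varphi_p)$ of $T$, with eigenvalues $\nu_p\ge0$,
$$I_{ijl}=\sum_{p,q,r}\nu_p^i\nu_q^j\nu_r^l\Big(\sum_u\varphi_p(u)\varphi_q(u)\varphi_r(u)\Big)^2.$$
Since $2\nu_p^2\nu_q^2\le\nu_p^3\nu_q+\nu_p\nu_q^3$, we get $I_{222}\le I_{312}$. The largest entry of $T^3$ lies on its diagonal, so $I_{312}\le\Lambda\operatorname{Tr}T^3\le\Lambda^2n$.

**(b), first half.** Let $s\le1$ and take $\psi=1$ in (2.3). By the Markov property,
$$\Sigma'=\mathbb E\sum_{A\ne B}J(A,B)|A||B|=\mathbb E\sum_A|A|\sum_{u\in A}\xi_A(u)\le\Lambda\chi\Sigma.$$
For any set $A\ni x$, (2.3) gives $\chi_x\le\sum_{u\in A}T_s(x,u)(1+\xi_A(u))$. Sum this over $x\in A$ and then over clusters $A$ with weight $|A|$. Cauchy–Schwarz and (a) give
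$$\Lambda^{-1}\chi\Sigma\le(Cn\chi)^{1/2}\big((1+\Lambda\chi)(\Sigma+\Sigma')\big)^{1/2}.$$
Hence the non-increasing function $y=n/\Sigma\asymp1/\chi$ satisfies $c-y\le-y'\le C$. Since $y(1)\asymp n^{-1/3}$, integration gives the claim.

**(c)** We may take $N\ge1$ and $s=s_M$. Let $s'=1-N^{-1/2}$. Explore the cluster of $x$ one vertex at a time, revealing the numbers of arrivals on the new pairs at that vertex. Stop when $N$ vertices have been found or the cluster is exhausted.

By the chain rule, the relative entropy $\mathrm{Ent}$ of the law of this exploration at time $s'$ with respect to its law at time $s$ is at most $\Lambda(s-s')^2\chi(s')$. Relative entropy dominates the squared Hellinger distance. Therefore
$$\mathbb P(|K_x(s)|\ge N)\le2\,\mathbb P(|K_x(s')|\ge N)+2\,\mathrm{Ent}\le C_M\chi(s')/N\le C_MN^{-1/2}.$$

**(b), second half.** At time $s_M$, let $N^*$ be the least integer with $\mathbb P(\max_x|K_x|\ge N^*)\le1/e$. Hutchcroft's universal tightness theorem [17, Theorem 2.2], valid on any weighted graph, gives
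$$\mathbb P(|K_x|\ge\alpha N^*)\le Ce^{-c\alpha}\,\mathbb P(|K_x|\ge N^*)\qquad(\alpha\ge1).$$
So $\chi_x\le C\,\mathbb E[|K_x|\wedge N^*]$. By (c), the expected number of vertices in clusters of size at least $n^{2/3}$ is at most $C_Mn^{2/3}$. Thus $N^*\le C_Mn^{2/3}$, and (c) completes the proof.

**(d)** Given a cluster $A$, the sum of $\phi_x$ over $x\notin A$ has conditional mean at most $\mathbb E\sum_x\phi_x$. So the variance is at most $\mathbb E\sum_A|A|^{2j+2}$, and (2.1) applies.

**(e)** For $s\le1$,
$$\|T_s\|_4^4\le\chi(s)^4+\lambda_2(s)\operatorname{Tr}T_s^3\le C\chi(s)^4+\Lambda\epsilon_nn^{4/3},$$
which suffices by (b). For $s>1$, use the first bound in (2.2) and the entrywise monotonicity of $\|\cdot\|_4$ on nonnegative matrices. ∎

### 3.2 Proof of Proposition 2.2

If $f_s$ is not concentrated, then clusters with different values of $f$ merge at a definite rate. Each merger lowers a bounded convex functional, so this cannot continue over many time scales.

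We choose, in this order, small $q\le1/2$, small $\eta$, large $L_0\ge M$, large $L$, and $n_0$. Let $s=s_{-t}$ with $L_0\le t\le L$. Write $T=T_s$ and $\chi=\chi(s)\asymp n^{1/3}/t$. We shall define $\gamma=\gamma_s\in[0,\Gamma]$ and show that
$$\mathbf Q[\,|f_s-\gamma|>\epsilon\,]>\epsilon\tag{3.1}$$
fails for some such $s$. This suffices, because
$$|f-\gamma|\le\epsilon+H1_{\{|f-\gamma|>\epsilon\}}+(f-H)_+$$
and the functions $|\cdot-\gamma|$ and $(\cdot-H)_+$ are convex.

By (2.2), every nonnegative function $F$ of vertex sets satisfies
$$\mathbf Q[F(K^A_\cdot(s))]\le\frac C{n\chi}\,\mathbb E\sum_{B\in\mathcal P_s^A}|B|^2F(B).\tag{3.2}$$

**Step 1: A quantile.** Consider the measure
$$\nu=\Sigma(s)^{-1}\,\mathbb E\sum_{B\in\mathcal P^A_s}|B|^2\delta_{f(B)}.$$
By BK, the expected number of pairs that are connected, but not off $A$, is at most $|A|\chi^2$. So $\nu$ has mass at least $1-CM/t\ge3/4$. Its first moment is at most $\Lambda n\chi/\Sigma(s)\le\Lambda^2$. Hence $\nu[0,\Gamma]\ge1/2$, and we can pick $\gamma\le\Gamma$ with $\nu[0,\gamma)\le q\le\nu[0,\gamma]$.

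By (3.2) and Proposition 2.1(c),
$$\mathbf Q[f_s<\gamma]\le Cq,\qquad \mathbf Q[\,|K^A_\cdot(s)|<\eta\chi^2\,]\le C\sqrt\eta.$$
We choose $q$ and $\eta$ so that both are at most $\epsilon/4$.

**Step 2: Low values of $f$ are seen from almost everywhere.** Put
$$h(x)=\mathbb E\,\#\{w\in K_x(s)\setminus A:\ f_s(w)\le\gamma\},\qquad Z=\{x:h(x)<q\chi_x(s)/2\}.$$
Step 1 gives $\sum_xh(x)\ge q\Sigma(s)$.

Let $v\ge0$ be a top eigenvector of $T$. Choose $b\in[0,1]$ so that $\phi=1_Z-b$ is orthogonal to $v$. Then
$$\mathbb E\sum_{B\in\mathcal P_s}\phi(B)^2=\langle\phi,T\phi\rangle\le\lambda_2(s)\,n.$$
The sum $\sum_x\phi(x)(q\chi_x-h(x))$ has the form $\mathbb E\sum_B\phi(B)Y_B$ with $|Y_B|\le|B|$. By Cauchy–Schwarz,
$$\frac{q\chi|Z|}{2\Lambda}\le\sum_x\phi(x)(q\chi_x-h(x))\le\big(\lambda_2(s)\,n\,\Sigma(s)\big)^{1/2}.$$
By (H-gap), $\lambda_2(s)/\chi\le Ct^{-3}$ for large $n$. So for $L_0$ large,
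$$\mathbf Q[1_Z]\le C|Z|/n\le Cq^{-1}t^{-3/2}\le\epsilon/4.$$

**Step 3: High values of $f$ touch low ones.** Assume (3.1). For $\mathcal K\in\mathcal P_1^A$, set
$$S=A\cup\mathcal K,\qquad U=\{x\in\mathcal K:\ f_s(x)>\gamma+\epsilon,\ |K^A_x(s)|\ge\eta\chi^2\}.$$
Write $\mathbb E^*Y=n^{-4/3}\,\mathbb E\sum_{\mathcal K}|\mathcal K|\,Y(\mathcal K)$. Steps 1 and 2 give $\mathbb E^*|U\setminus Z|\ge\epsilon/4$. Therefore
$$\mathbb E^*\sum_{x\in U}h(x)\ge c_1\chi,\qquad c_1=q\epsilon/(8\Lambda).\tag{3.3}$$

We now bound $h(x)$ from above, treating $S\ni x$ as a deterministic set. Let $\epsilon'=\epsilon/(2\Gamma+2)$, and use (2.3) with
$$\psi(B)=1\{f(B)\le\gamma+\epsilon/2,\ |B|\le\chi^2/\eta\}.$$
A vertex $w$ counted by $h(x)$ falls into one of three cases, all at time $s$:

1. $|K_x|\notin[\eta\chi^2,\chi^2/\eta]$;
2. $|K_w\setminus K_w^S|\ge\epsilon'\eta\chi^2$;
3. $w\notin S$ and $\psi(K^S_w)=1$.

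Indeed, outside the first two cases, $|K_w^S|\ge(1-\epsilon')|K_w|$, while $g(K^S_w)\le g(K^A_w)\le\gamma|K_w|$.

The first case contributes at most $C\sqrt\eta\,\chi$, by Proposition 2.1(c) and (2.1). For the second, count the vertices $z\in K_w\setminus K_w^S$. A self-avoiding path from $w$ to $z$ passes through some $u\in S$, and $x$ attaches to it on one of the two sides of $u$. By BK, the expected number of such pairs $(w,z)$ with $w\in K_x$ is at most $2\chi^2T^21_S(x)$. The third case is bounded by (2.3). Altogether,
$$h(x)\le C\sqrt\eta\,\chi+\frac2{\epsilon'\eta}\,T^21_S(x)+\sum_{u\in S}T(x,u)\,\xi_S(u).\tag{3.4}$$

We sum (3.4) over $x\in U$ and control two error terms. First, by (2.1) and the square bound,
$$\mathbb E^*\langle1_{\mathcal K},T^21_S\rangle\le n^{-4/3}\chi(1)\big(|A|\chi^2+\operatorname{Tr}(T_1^2T^2)\big)\le CM\chi/t.$$
Second, consider $x\in U$ and $u\in\mathcal K\setminus U$. They lie in different clusters of $\mathcal P_s^A$, so a path between them in $\mathcal K$ has a first edge that is absent from $G_s$. The vertex accounting for the factor $|\mathcal K|$ attaches to the path before or after that edge. Hence
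$$\mathbb E^*\langle1_U,T1_{S\setminus U}\rangle\le n^{-4/3}\chi(1)\Big(|A|\chi+(1-s)\big[\operatorname{Tr}(T^3JT_1)+\operatorname{Tr}(T^2JT_1^2)\big]\Big)\le CM/t.$$

Recall that $\xi_S\le\Lambda\chi$ and $\mathbb E^*|U|\le C$. Taking $\eta$ small and then $L_0$ large, we deduce from (3.3) and (3.4) that
$$\mathbb E^*\sum_{u\in U}T1_{\mathcal K}(u)\,\xi_S(u)\ge c_1\chi/2.$$
Proposition 2.1(a) gives $\mathbb E^*\sum_{u\in\mathcal K}(T1_{\mathcal K}(u))^2\le C$. Cauchy–Schwarz and $\xi_S^2\le\Lambda\chi\,\xi_S$ then yield
$$\mathbb E^*\sum_{u\in U}\xi_S(u)\ge c\,c_1^2\,\chi.\tag{3.5}$$

**Step 4: Dissipation.** Put $\hat g(B)=|B|+g(B)$ and
$$\mathcal E(s)=\mathbf Q\Big[\frac1{1+f_s}\Big]=n^{-4/3}\,\mathbb E\sum_{B\in\mathcal P^A_s}|K_B^A(1)|\,\frac{|B|^2}{\hat g(B)}\in[0,C].$$
When $B$ and $B'$ merge, the sum drops by the size of their common final cluster times
$$D(B,B')=\frac{\hat g(B)\hat g(B')}{\hat g(B)+\hat g(B')}\Big(\frac1{1+f(B)}-\frac1{1+f(B')}\Big)^2.$$
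By the Mecke formula for Poisson processes, for almost every $s$,
$$-\mathcal E'(s)=n^{-4/3}\,\mathbb E\sum_{\{B,B'\}\subset\mathcal P^A_s}J(B,B')\,D(B,B')\,|K^A_B(1)\cup K^A_{B'}(1)|.$$

Keep only the pairs in which $B$ lies in the set $U$ of $\mathcal K=K^A_B(1)$, while $B'$ lies outside $\mathcal K$ and $\psi(B')=1$. No pair is kept twice, since $f(B)>f(B')$. For these pairs $|B|\ge\eta^2|B'|$, so $D(B,B')\ge c\,\epsilon^2\eta^2|B'|$. Given $\mathcal K$ and its history, the clusters outside it are those of a fresh percolation off $S$. So (3.5) gives
$$-\mathcal E'(s)\ge c\,\epsilon^2\eta^2\,\mathbb E^*\sum_{u\in U}\xi_S(u)\ge c_2\,\chi(s),$$
where $c_2>0$ does not depend on $L$.

If (3.1) held for every $t\in[L_0,L]$, integration would give $c_2\log(L/L_0)\le C$. This is false for large $L$. ∎

### 3.3 Proof of Proposition 2.3

Let $s=s_t$ and take $M\ge|t|\vee1$. Call $A\in\mathcal P_s$ *admissible* if $\eta\le n^{-2/3}|A|\le M$. Apply Proposition 2.2 to $A$ and $g(y)=nJ(A,y)/|A|$, so that $f(B)=\kappa(A,B)$. Call the resulting constant $\gamma(A)$.

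Write $s'=s_{-L}$ and $\chi'=\chi(s')$. The Markov property and (3.2) give
$$n^{-8/3}\,\mathbb E\sum_{A\text{ adm.}}\ \sum_{B\in\mathcal P_s\setminus\{A\}}|A|^2|B|^2\,|\kappa(A,B)-\gamma(A)|\le CH\epsilon+C\mathcal R,\tag{3.6}$$
where
$$\mathcal R=\frac1{n^{7/3}\chi'}\,\mathbb E\sum_{A\text{ adm.}}\ \sum_{B\in\mathcal P_{s'}^A}|A|^2|B|^2(\kappa(A,B)-H)_+.$$
The sets $B$ in $\mathcal R$ are the clusters of $G_{s'}$ disjoint from $A$. Fix $\vartheta\in(0,1)$ and split the sum by the size of $B$.

If $|B|<\vartheta\chi'^2$, we use $(\kappa-H)_+\le\kappa$ and condition on $B$. The conditional mean of $\sum_AJ(A,B)|A|$ is at most $\Lambda|B|\chi(1)$. By Proposition 2.1(c), these terms contribute at most $C\sqrt\vartheta$ to $\mathcal R$.

For the remaining terms we use $(\kappa-H)_+\le\kappa^2/H$. Two applications of (2.1), followed by the square bound, give
$$\mathbb E\sum_{A,B}|A||B|J(A,B)^2\le\chi(s)\chi'\operatorname{Tr}(T_s^2JT_{s'}^2J)\le Cn\chi'^3.$$
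Since $|A||B|\ge\eta\vartheta n^{2/3}\chi'^2$, these terms contribute at most $C/(H\eta\vartheta)$.

Neither bound depends on $L$. Choosing $\vartheta$, then $H$, then $\epsilon$, we make (3.6) arbitrarily small for large $n$. The probability that some cluster has more than $Mn^{2/3}$ vertices is at most $C/M^2$. So, with probability as close to $1$ as we wish, $\kappa(A,B)$ is uniformly close to $\gamma(A)$ over all distinct clusters of size at least $\eta n^{2/3}$. As $\kappa$ is symmetric, all these numbers $\gamma(A)$ are close to each other. ∎

### 3.4 Proof of Lemma 2.5

Let $S_j=\sum_Bm_B^j$, the sum running over all blobs. Proposition 2.1 and (2.1) give
$$\mathbb ES_2\asymp k^{-1},\quad \mathbb ES_3\le Ck^{-3},\quad \mathbb ES_8\le Ck^{-13},\quad \operatorname{Var}S_2\le Ck^{-5},\quad \operatorname{Var}S_3\le Ck^{-9}.$$
By Proposition 2.1(c), blobs of mass below $\eta$ contribute at most $C\sqrt\eta$ to $\mathbb ES_2$. Taking $\eta=ck^{-2}$ shows that $\mathbb ES_3\asymp k^{-3}$. Taking $\eta=k^{-6}$ shows that dust contributes $O(k^{-3})$ to $\mathbb ES_2$ and $O(k^{-9})$ to $\mathbb ES_3$.

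So $\sigma_2$ and $\sigma_3$ are concentrated, and $\max m_B=O_{\mathbb P}(k^{-13/8})$. The masses $a_nm_B$ therefore satisfy the conditions of Theorem 2.4 that do not involve $q$, with $\eta_0=1/10$ and $r_0=7$.

Given $\mathcal F$, the number of arrivals between big blobs $A\ne B$ by time $s_t$ is Poisson with mean $(t+k)\kappa(A,B)m_Am_B$. Keep each arrival with probability $\kappa_n/\kappa(A,B)$. This yields the rank-1 process with $q=(t+k)\kappa_n/a_n^2$. The conditional mean number of deleted arrivals is at most $(M+k)(\bar\kappa_n-\kappa_n)\sigma_1^2$. This is $o_{\mathbb P}(1)$ by (2.4), since $\sigma_1\le k^6\sigma_2$.

For part 2, condition on a dust blob $B$. Split the path at its first entry into $B$ and its last exit from $B$. By BK and the argument for (2.2), the expected number of pairs is at most
$$C_Mk^2\,\mathbb E\sum_{B\text{ dust}}|B|^2\le C_Mn^{4/3}/k.$$

It remains to prove that $\theta_n^*$ is tight. Let $S(t)=n^{-4/3}\sum_{A\in\mathcal P_{s_t}}|A|^2$. Then $\mathbb ES(0)\le C$. Also $S(0)\ge S(-j)\ge c/j$ with probability at least $1-Cj^{-3}$, for each fixed $j$ and large $n$. So $S(0)$ is tight in $(0,\infty)$. By part 2, so is the sum of the squared component masses of $\mathcal H_0$.

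That sum increases with $q$, and $\|\mathbf Z(\lambda)\|_2$ tends in probability to $0$ as $\lambda\to-\infty$ and to $\infty$ as $\lambda\to\infty$. Comparison with Theorem 2.4 at fixed large $|\lambda|$ shows that $\theta_n^*$ is tight. It follows that $\kappa_n=a_n^2\beta_n+o_{\mathbb P}(1)$, which completes part 1. ∎

### 3.5 Proof of Proposition 2.7

Let $|t|\le M$ and $\delta=(t+k)n^{-1/3}$. Write $T=T_{s_{-k}}$, and let $d_0$ be the distance in $G_{s_{-k}}$. Let $Dn^{1/3}$ be the largest diameter of a blob. Since $\max m_B\to0$, Lemma 2.6 gives $D\to0$ in probability.

A *chain* with $j$ links from $x$ to $y$ consists of distinct blobs $B_0,\dots,B_j$ and vertices $u_i,v_i\in B_i$, such that $u_0=x$, $v_j=y$, and each $v_{i-1}u_i$ is a late edge of $G_{s_t}$. Its *length* is $j+\sum_id_0(u_i,v_i)$, which is at least $d(x,y)$.

**Step 1: The length of a chain.** Given $\mathcal F$, sample i.i.d. big blobs $B_0,B_1,\dots$ with law $m_B^2/\sigma_2$. When $B_{i-1}\ne B_i$, choose $(v_{i-1},u_i)\in B_{i-1}\times B_i$ with probability proportional to $J$, independently for each $i$. Let $\zeta_i=n^{-1/3}d_0(u_i,v_i)$ if $B_{i-1},B_i,B_{i+1}$ are distinct, and $\zeta_i=0$ otherwise.

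The sequence $(\zeta_i)_{i\ge1}$ is stationary, 2-dependent and bounded by $D$. Let $\bar\zeta_n$ be its mean given $\mathcal F$. Then
$$\bar\zeta_n\le\frac{n^{-7/3}}{\kappa_n^2\sigma_2^3}\sum_{A,B,A'\text{ distinct}}|A||A'|\sum_{u,v\in B}J(A,u)J(v,A')\,d_0(u,v).$$
By BK, $\mathbb E\sum_B\sum_{u,v\in B}d_0(u,v)\le\Lambda n\chi(s_{-k})^2$. By the Markov property, the sum in the display therefore has mean at most $Cn\chi(s_{-k})^4$. Hence $\bar\zeta_n=O_{\mathbb P}(1/k)$.

Fix $N$. Call a chain of big blobs *bad* if it has $j\le Nk$ links and its length differs from $j\bar\zeta_nn^{1/3}$ by more than $\epsilon n^{1/3}$. With high probability, the two end blobs and the links themselves contribute negligibly to the length. On that event, the conditional mean number of bad chains, summed over $x$ and $y$, is at most
$$n^{4/3}\sum_{j\le Nk}\sigma_2\big((t+k)\bar\kappa_n\sigma_2\big)^j\ \mathbb P\Big(\Big|\sum_{1\le i<j}(\zeta_i-\bar\zeta_n)\Big|>\frac\epsilon2\ \Big|\ \mathcal F\Big).$$
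Here $(t+k)\bar\kappa_n\sigma_2=1+O_{\mathbb P}(1/k)$. By Chebyshev's inequality, the probability is at most $20NkD\bar\zeta_n/\epsilon^2=o_{\mathbb P}(1)$. So there are $o_{\mathbb P}(n^{4/3})$ bad chains.

**Step 2: Geodesics are almost chains.** Fix a geodesic from $x$ to $y$, and let $B_0$ be the blob of $u_0=x$. Let $v_i$ be the last vertex of the geodesic in $B_i$. Let $u_{i+1}$ be the next vertex and $B_{i+1}$ its blob. This defines a chain.

Let $\pi_i$ be a shortest early path from $u_i$ to $v_i$. Cut the part of the geodesic between $u_i$ and $v_i$ into pieces at its visits to $\pi_i$. Each piece spans a subpath of $\pi_i$, and these subpaths cover $\pi_i$. A piece with only early edges is at least as long as the subpath it spans. So the length of the chain exceeds $d(x,y)$ by at most $X(x,y)$, the number of edges of the paths $\pi_i$ that are spanned by a piece containing a late edge.

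Such a piece is edge-disjoint from the self-avoiding path that follows the chain up to $v_i$ and the geodesic afterwards. This is because the geodesic never returns to $B_l$ after $v_l$. Split the piece at its first late edge. BK and the square bound give
$$\mathbb E\sum_{x,y}X(x,y)\le\chi(s_t)^2\,\delta\,\operatorname{Tr}(TJT\,T_{s_t}JT)\le C_Mn^{5/3}k^{-2}.$$
BK also bounds the expected total number of late edges on the chosen geodesics by $\Lambda\delta n\chi(s_t)^2\le C_Mkn^{4/3}$.

**Conclusion.** We discard a set of pairs of expected size at most $C_Mn^{4/3}/N$, and $o_{\mathbb P}(n^{4/3})$ further pairs. For each remaining pair:

- the chain of Step 2 has at most $Nk$ links;
- it uses only big blobs, by Lemma 2.5;
- $X(x,y)\le\epsilon n^{1/3}$;
- no bad chain joins the pair.

The chain of Step 2 then gives $\ell\le Nk$ and $n^{-1/3}d\ge\bar\zeta_n\ell-2\epsilon$. A chain with $\ell$ links gives $n^{-1/3}d\le\bar\zeta_n\ell+\epsilon$. Since $N$ and $\epsilon$ are arbitrary, the proof is complete. ∎

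### 3.6 Proof of the main theorems

**Proof of Theorem 1.1.** Put $\varrho_n^*=\bar\zeta_n/(a_n^2\sigma_2)$, which is tight. Pass to a subsequence along which
$$(a_n,\beta_n,\theta_n^*,\varrho_n^*)\Rightarrow(a,\beta,\theta,\varrho),$$
where $a,\beta>0$ are constants. Let $t_n\to t$.

*Convergence with random parameters.* When one partition refines another, the squared $\ell^2$ distance between their ranked masses is at most the difference of their squared norms [3, Lemma 17]. By part 2 of Lemma 2.5, the ranked masses of $G_{s_{t_n}}$ and $\mathcal H_{t_n}$ thus differ by $o_{\mathbb P}(1)$ in $\ell^2$. Theorem 2.4, applied conditionally on $\mathcal F$, shows that the rescaled sizes converge to $\mathbf Z(\theta+\beta t)$. The rank-1 masses evolve as a multiplicative coalescent, so the Feller property [3, Proposition 5] gives joint convergence at several times.

The limiting masses are distinct and positive. So with high probability $\mathcal C_i$ contains the $i$-th component of $\mathcal H_{t_n}$, and it has $o_{\mathbb P}(n^{2/3})$ further vertices. Proposition 2.7 now shows that the spaces $(\mathcal C_i,n^{-1/3}d,a_nn^{-2/3}\mu)$ converge jointly in the Gromov–Prokhorov sense. Given $(\theta,\varrho)$, the limit is $\mathcal M(\theta+\beta t)$ with distances multiplied by $\varrho$.

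*The parameters are deterministic.* For $t\le-1$ and $z\ge0$, consider the sum over connected pairs of $G_{s_t}$,
$$R_n(t,z)=n^{-4/3}\sum_{x\leftrightarrow y}e^{-zn^{-1/3}d(x,y)}.$$
Proposition 2.1(d) gives $\operatorname{Var}R_n(t,z)\le C|t|^{-5}$. Given $(\theta,\varrho)$, the limit of $R_n(t,z)$ has mean $a^{-2}F(\theta+\beta t,\varrho z)$, where
$$F(\lambda,z)=\mathbb E\sum_i\iint_{\mathcal M_i(\lambda)^2}e^{-z\,d(x,y)},$$
the integrals being taken against the mass measure. Consequently
$$\operatorname{Var}F(\theta+\beta t,\varrho z)\le C|t|^{-5}.\tag{3.7}$$

We estimate $F$ in $G(n,p)$ with $np<1$. The expected number of vertices at distance $j$ from a given vertex is at most $(np)^j$. The sum over $j$ of the deficits is $(1-np)^{-1}-\mathbb E|K_x|$, which is $O(n^{-1}(1-np)^{-4})$ by [19, Theorem 1.1]. The variance bound (d) supplies uniform integrability, so in the limit
$$F(\lambda,z)=\frac1{|\lambda|+z}+O(\lambda^{-4}),\qquad \lambda\to-\infty,$$
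uniformly in $z\ge0$.

Let $(\theta',\varrho')$ be an independent copy of $(\theta,\varrho)$. As $t\to-\infty$, almost surely,
$$t^2\big[F(\theta+\beta t,0)-F(\theta'+\beta t,0)\big]\to\frac{\theta-\theta'}{\beta^2},\qquad |t|\,F(\theta+\beta t,\varrho|t|)\to\frac1{\beta+\varrho}.$$
By (3.7), $\theta$ and $\varrho$ are therefore constants.

To see that $\varrho>0$, retain each arrival with probability $e^{-zn^{-1/3}}$. A geodesic of length $j$ survives with probability at least $e^{-zjn^{-1/3}}$. For $z>0$ and large $n$, this gives
$$\mathbb ER_n(t,z)\le n^{-1/3}\chi\big(e^{-zn^{-1/3}}\big)\le C/z.$$
If $\varrho$ were $0$, the limiting mean would be positive and independent of $z$, a contradiction.

Let $\theta_n$ and $\varrho_n$ be medians of $\theta_n^*$ and $\varrho_n^*$. Every subsequential limit is deterministic. So the medians lie in compact subsets of $\mathbb R$ and $(0,\infty)$ for large $n$, and differ from $\theta_n^*$ and $\varrho_n^*$ by $o_{\mathbb P}(1)$. This proves part 1, and part 2 in the Gromov–Prokhorov sense.

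*GHP convergence.* For each fixed $r$ and $i$, Lemma 2.6 shows that the smallest rescaled mass of a ball of radius $rn^{1/3}$ in $\mathcal C_i$ is bounded below in probability. (A ball centred at a vertex of smaller eccentricity is all of $\mathcal C_i$.) Thus a large finite sample from $\mathcal C_i$ is $rn^{1/3}$-dense with probability close to $1$. The limit is compact with full support, so Gromov–Prokhorov convergence upgrades to GHP convergence [5, Theorem 6.1]. ∎

**Proof of Theorem 1.2.** Clearly (b) implies (a).

Assume (a). For a cluster $\mathcal C$ of $G_{s_{t_n}}$, let
$$\Delta(\mathcal C)=\sum_{\text{blobs }B\subset\mathcal C}\big|w_n(B)-\bar w_n|B|\big|\le|\mathcal C|.$$
By (2.2) and (2.4),
$$\mathbb E\sum_{\mathcal C}\Delta(\mathcal C)^2\le C_Mk\,\mathbb E\sum_B|B|\,\big|w_n(B)-\bar w_n|B|\big|=o(n^{4/3}).$$
This gives (c). It also gives the Prokhorov statement, since all blobs have diameter $o_{\mathbb P}(n^{1/3})$.

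Finally, assume (c), and suppose that $\lambda_2(s)\ge\epsilon n^{1/3}$ along a subsequence, for some $s=s(n)\le1$. Since $\lambda_2\le\chi$, Proposition 2.1(b) gives $s=s_{t_n}$ with $t_n$ bounded. The top two unit eigenvectors of $T_s$ satisfy
$$\varphi(x)^2\le T_s^3(x,x)/\lambda_2(s)^3\le\Lambda\epsilon^{-3}/n.$$
Their span therefore contains a uniformly bounded $\phi$ with $\|\phi\|_2^2=n$ and $\sum_x\phi(x)\chi_x(1)=0$. For this function,
$$\mathbb E\sum_i\phi(\mathcal C_i)^2=\langle\phi,T_s\phi\rangle\ge\epsilon n^{4/3}.$$

On the other hand, (c) applied to an affine function of $\phi$ gives $\phi(\mathcal C_i)=o_{\mathbb P}(n^{2/3})$ for each $i$. Clusters smaller than $\eta n^{2/3}$ contribute $O(\sqrt\eta\,n^{4/3})$ to the expectation, and the number of other clusters is tight. Moreover $n^{-4/3}\sum_i|\mathcal C_i|^2$ is bounded in $L^2$. So the expectation is $o(n^{4/3})$, a contradiction. ∎

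## Appendix A. The lower mass bound

We prove Lemma 2.6 by the arguments of Kozma and Nachmias [20] and Nachmias and Peres [22], followed by a multiscale step like those in [4, 9]. Fix $s\le s_M$. The *levels* around $x$ are its spheres for the graph distance.

**One arm.** Let $\pi(r)$ be the supremum, over $x$ and $W$, of the probability that $\operatorname{ecc}(x)\ge r$ off $W$. Given the first $j$ levels, if level $j$ has $N$ vertices, then level $j+r$ is nonempty with probability at most $N\pi(r)$.

Let $r\le n^{1/3}$ be an integer and $\epsilon<1$. If the cluster has fewer than $\epsilon r^2$ vertices, some level in $[r,2r)$ has fewer than $\epsilon r$ vertices. Stopping at the first such level and using Proposition 2.1(c), we get
$$\pi(3r)\le C_M\epsilon^{-1/2}r^{-1}+\epsilon r\,\pi(r)^2.$$
For $b$ large and $\epsilon=b^{-4/3}$, the bound $\pi(r)\le b/r$ implies $\pi(3r)\le b/(3r)$. By induction, $\pi(r)\le b_M/r$ for all $r\le n^{1/3}$ and some constant $b_M$.

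**Thin balls.** We claim that for $r\le n^{1/3}$,
$$\mathbb P\big(\operatorname{ecc}(x)\ge r,\ |\mathrm{Ball}(x,r)|\le\vartheta r^2\big)\le C_Mr^{-1}e^{-c_M/\vartheta}.\tag{A.1}$$
We may assume that $\vartheta$ is small, and that $\vartheta r\ge1$, since otherwise the event is empty. On the event, at least $r/4$ levels in $[r/2,r]$ have at most $8\vartheta r$ vertices. From such a level, the exploration survives $l=\lceil16b_M\vartheta r\rceil$ more levels with conditional probability at most $1/2$. After reaching level $r/2$, it must do so at least $r/(4l)-1$ times. This proves (A.1).

**All scales.** Let $r$ be as in the lemma and $r_j=2^{-j}rn^{1/3}$. Call $x$ *$j$-thin* if
$$\operatorname{ecc}(x)\ge r_j\qquad\text{and}\qquad|\mathrm{Ball}(x,r_j)|\le\vartheta8^{-j}r_0^2.$$
If $x$ is $0$-thin, there is a last $j$ for which it is $j$-thin. Then $\mathrm{Ball}(x,r_{j+1})$ has more than $\vartheta8^{-j-1}r_0^2$ vertices. Each of them satisfies the event in (A.1) with radius $r_{j+1}$ and parameter $4\vartheta2^{-j}$.

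By Markov's inequality, a $0$-thin vertex exists with probability at most
$$C_Mr^{-3}\vartheta^{-1}\sum_{j\ge0}16^je^{-c_M2^j/\vartheta}.$$
This tends to $0$ with $\vartheta$. ∎

## Appendix B. Verification of the assumptions

**Proof of Corollary 1.3.** Let $\Omega$ be the degree, and let $\hat D$ be the Fourier transform of the random walk step. Define $p_c$ by $\mathbb E|K_x|=\lambda_0n^{1/3}$, with $\lambda_0$ a small constant. For these graphs, [13] proves that $p_c\Omega$ is bounded and that the triangle diagram at $p_c$ is bounded. It also proves (Sections 5 and 6 there) the infrared bound
$$\hat\tau_p(\omega)\le\frac C{1-\hat D(\omega)},\qquad \omega\ne0,\ p\le p_c,$$
for the Fourier transform of the two-point function.

Take $J$ to be $-\log(1-p_c)$ times the adjacency matrix. Then (H-size) and (H-triangle) hold. The eigenvalues of $T_s$ are the numbers $\hat\tau_p(\omega)$. So $\lambda_2(s)=O(dr^2)$ on the tori, and $\lambda_2(s)=O(d)$ on the Hamming graphs. Both bounds are $o(n^{1/3})$. ∎

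**Proof of Corollary 1.4.** For $s<1$, counting paths gives $T_s\le R_s:=(I-sJ)^{-1}$. The spectral assumptions give
$$R_s^3(x,x)\le C+\frac C{n(1-s)^3}.$$
Conditioning on one cluster and applying BK, as in [2], yields
$$T'\ge TJT-RER,\qquad E(a,b)=(RJR)(a,b)\,R(a,b).$$
The row sums of $E$ are the diagonal entries of $JR^3$. Since $J$ has zero diagonal, the spectral expansion bounds them by
$$\frac C{n(1-s)^3}+CJ^2(a,a)\le\frac C{n(1-s)^3}+C\max J_{xy}.$$

The nonnegative matrix $\Delta=R-T$ satisfies $\Delta'\le\Delta JR+RJ\Delta+RER$. Use the norm $\|\Delta\|=\max_x(\Delta v)_x/v_x$, which dominates the operator norm of a symmetric nonnegative matrix. Gronwall's lemma gives
$$\|\Delta_s\|\le\frac C{n(1-s)^4}+\frac{C\max J_{xy}}{(1-s)^2}.$$
For a large constant $b$, large $n$ and $1-s\ge bn^{-1/3}$, this is at most $1/(2(1-s))$. In that range $\chi_x(s)\asymp(1-s)^{-1}$ for every $x$, and
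$$\lambda_2(s)\le C+\|\Delta_s\|\le C\chi(s)^4/n+o(n^{1/3}).$$
So all three assumptions hold for $(1-bn^{-1/3})J$, and this time change only shifts the window. ∎
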